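\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times,amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}{Example}

\newcommand{\argmin}{\mathop{\mathrm{argmin}}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\TV{\mathrm{TV}}
\def\BV{\mathrm{BV}}
\def\cA{\mathcal{A}}
\def\cC{\mathcal{C}}
\def\cF{\mathcal{F}}
\def\cQ{\mathcal{Q}}
\def\htheta{\hat\theta}
\def\ttheta{\tilde\theta}

\begin{document}

\title{The Routed Fused Lasso: Minimax Denoising over Every Graph\\ in Almost-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A signal on a connected graph with $n$ nodes and $m$ edges has total variation at most $t$ and is observed in noise. Padilla, Sharpnack, Scott and Tibshirani showed that a mean squared error of order $t^{2/3}n^{-2/3}$ is always attainable in linear time, and that this is optimal on trees of bounded degree. On other graphs it can be far from optimal. We determine the minimax risk up to universal constants for every connected graph, every $t$ and every noise level. The rate depends on the graph only through a sequence of isoperimetric constants, which record how many disjoint sets have a small boundary relative to the square root of their size. We also give an estimator that attains this rate without knowing $t$ and can be computed in $m^{1+o(1)}$ time. The main tool is a lemma showing that nodes can be averaged in large groups, with low congestion on the edges, unless many such sets exist. As consequences we obtain the exact rate on trees of arbitrary degree, and we show that on the 2d grid the ordinary fused lasso misses the minimax rate by a factor of at least $\log^{1/4}n$, however its tuning parameter is fixed.
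\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be a connected simple graph with $n\ge2$ nodes and $m$ edges. We wish to recover $\theta_0\in\R^V$ from
\begin{equation}\label{eq:model}
y_v=\theta_{0,v}+\epsilon_v,\qquad v\in V,
\end{equation}
knowing that it varies little across edges. The total variation of $\theta$ and the bounded variation class are
\[
\TV(\theta)=\sum_{\{v,w\}\in E}|\theta_v-\theta_w|,\qquad \BV_G(t)=\{\theta\in\R^V:\TV(\theta)\le t\}.
\]
The standard estimator for this class is the \emph{fused lasso} \citep{rof,tib},
\begin{equation}\label{eq:fl}
\htheta_G=\argmin_{\theta\in\R^V}\ \tfrac12\|y-\theta\|_2^2+\lambda\,\TV(\theta).
\end{equation}
\citet{dfs} proved that its mean squared error (MSE) is of order at most $t^{2/3}n^{-2/3}$ on every connected graph. They obtained the same bound for a linear-time method, the fused lasso along a depth-first search (DFS) ordering, and a matching lower bound on trees of bounded degree. Their rate describes the hardest graphs. We ask what the best rate is on a \emph{given} graph, and whether it can be attained at nearly the same computational cost.

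\subsection{Summary of results}

For $S\subseteq V$, let $\partial S$ be the set of edges with exactly one end in $S$. For $2\le j\le n$ define
\[
\rho_j=\max_{S_1,\dots,S_j}\ \min_{i\le j}\ \frac{\sqrt{|S_i|}}{|\partial S_i|},
\]
where the maximum is over $j$ disjoint nonempty sets of nodes. Put $\mu_k=0$ for $k\ge n$, and
\begin{equation}\label{eq:rate}
\mu_k^2=\max_{k<j\le n}\rho_j^2\min\Big\{1,\frac{\log(ej/k)}{k}\Big\}\quad(1\le k<n),
\qquad
R_G(t,\sigma)=\frac1n\min_{k\ge1}\big\{\sigma^2k+t^2\mu_k^2\big\}.
\end{equation}
Our results are as follows.
\begin{enumerate}
\item For every connected $G$, $t\ge0$ and $\sigma>0$, the minimax MSE over $\BV_G(t)$ under $N(0,\sigma^2)$ errors lies between two universal multiples of $R_G(t,\sigma)$ (Theorems \ref{thm:upper} and \ref{thm:lower}). There are no logarithmic losses and no conditions on degrees or on the range of $t$.
\item One estimator, which we call the \emph{routed fused lasso}, attains this rate for all $t$ simultaneously, also under sub-Gaussian errors. A version with the same guarantee can be computed in $m^{1+o(1)}$ time (Theorem \ref{thm:fast}).
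\item On a tree, the rate is determined by how evenly the tree can be cut into subtrees (Corollary \ref{cor:tree}). For maximum degree $d$, this improves the factor $d^{-4/3}$ in the lower bound of \citet{dfs} to $d^{-1/3}$.
\item A new estimator is needed. On the 2d grid with $t=\sqrt n$ and $\sigma=1$, the minimax MSE is of order $n^{-1/2}\log^{1/2}n$, while the worst-case MSE of \eqref{eq:fl} is at least of order $n^{-1/2}\log^{3/4}n$ for every $\lambda$ (Corollary \ref{cor:grid} and Proposition \ref{prop:fl}).
\end{enumerate}

\subsection{Assumptions and notation}

For upper bounds, the errors in \eqref{eq:model} are independent and satisfy
\begin{equation}\label{eq:subg}
\E\epsilon_v=0,\qquad \P(|\epsilon_v|>a)\le Me^{-a^2/(2\sigma^2)}\quad\text{for all }a\ge0,
\end{equation}
with $M$ and $\sigma$ known. We write $\|x\|_n^2=\|x\|_2^2/n$, and $\xi$ for a standard Gaussian vector. The letters $c,C$ denote positive constants that may change from line to line. They are universal, except that in Theorem \ref{thm:upper} and its proof they may depend on $M$. The relation $\asymp$ means equality up to such constants.

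Let $J(\rho)$ be the largest number of disjoint nonempty sets satisfying $|\partial S|\le\sqrt{|S|}/\rho$. For $j\ge2$, we have $J(\rho)\ge j$ exactly when $\rho_j\ge\rho$. The sequence $\mu_k$ is nonincreasing. Singletons show that $\rho_j\ge1/n$. The smallest of $j$ disjoint sets has at most $n/j$ nodes and a nonempty boundary, so $\rho_j^2\le n/j$. Hence
\begin{equation}\label{eq:range}
1/n\le\rho_{k+1}\le\sqrt k\,\mu_k\le\sqrt{n/k},\qquad 1\le k<n.
\end{equation}
In particular $R_G(t,\sigma)\le C(\sigma^2/n+\sigma^{4/3}t^{2/3}n^{-2/3})$, which recovers the rate of \citet{dfs}.

\subsection{Related work}

\paragraph{Computational.}
The fused lasso reduces to maximum flow \citep{hoch,cd}, and maximum and minimum-cost flows can be found in almost-linear time \citep{chen,brand}. Every graph also has a tree that approximates all of its cuts within a polylogarithmic factor and can be built in near-linear time \citep{rst,peng,adk}. We run DFS on this tree, adapting the idea of \citet{dfs}, and then use flows to remove the polylogarithmic loss. For a general family of convex constraints, \citet{ney2} gives polynomial-time estimators that are minimax up to polylogarithmic factors.

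\paragraph{Theoretical.}
The rate on the chain goes back to \citet{mvg}. Graph-dependent upper bounds for \eqref{eq:fl} were obtained by \citet{wsst} and \citet{hr}, and \citet{pad} treats heavier-tailed noise. On grids, the bounds of \citet{hr} and \citet{cg} match the lower bound of \citet{swt} up to logarithmic factors. The recent papers of \citet{cgh} and \citet{zhang} study the pointwise behavior of \eqref{eq:fl}. We know of no earlier matching upper and lower bounds over $\BV_G(t)$ for general graphs, or even for general trees.

\citet{ney1} expresses the minimax rate over any bounded convex set through its local entropy, which then has to be computed. The result closest in form to ours is that of \citet{wang}, who finds the minimax rate for monotone flows on every rooted tree and attains it in $O(n^2\log n)$ time. That is a different parameter set, but its rate also involves a truncated logarithm like the one in \eqref{eq:rate}. This expression is familiar from the entropy numbers of $\ell_1$ balls \citep{schutt}. Quantities like $\rho_j$, with $|S|$ in place of $\sqrt{|S|}$, appear in higher-order Cheeger inequalities \citep{lot}.

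Our proofs borrow several ideas. Analyzing a multiscale total variation estimator through an interpolation inequality follows \citet{alm}, who work in Euclidean domains. The prototype of such an inequality is due to \citet{cdpx}, and we prove ours by the truncation argument of \citet{ledoux}. The averaging operators required by that argument are not given in advance on an arbitrary graph, and constructing them is our main task. For this we use the duality between flows and metrics \citep{lr}, and radii like those used in facility location \citep{mp}.

\subsection{Outline}

Section \ref{sec:method} proves the partition lemma and defines the estimator. Section \ref{sec:bv} gives the upper and lower bounds and applies them to trees and grids. Section \ref{sec:comp} treats computation, and Section \ref{sec:disc} concludes. Remaining proofs are in Appendix \ref{app}.

\section{The routed fused lasso}\label{sec:method}

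\subsection{Partitions with low congestion}

A \emph{routed partition} is a partition $\cQ$ of $V$ into cells, not necessarily connected, together with a simple path from $v$ to $w$ for each ordered pair of nodes in a common cell $Q$. Each such path carries $1/|Q|$ units of flow, and the \emph{load} of an edge is the total flow through it. Large cells average out noise, while small loads keep the bias small. The following lemma identifies the only obstruction to having both.

\begin{lemma}\label{lem:part}
Let $\kappa>0$, let $\psi:(0,\infty)\to[0,\infty)$ be nonincreasing, and put
\[
D=\max_{\cF}\sum_{S\in\cF}|S|\,\psi\Big(\max\Big\{|S|,\frac{\kappa^2|\partial S|^2}{|S|}\Big\}\Big),
\]
where $\cF$ ranges over families of disjoint nonempty sets. There is a random routed partition $\cQ$, taking at most $m+1$ values, such that every edge has expected load at most $3840\kappa$ and
\[
\E\sum_{Q\in\cQ}|Q|\,\psi(|Q|)\le480D.
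\]
\end{lemma}

\begin{proof}
Minimizing the displayed expectation subject to the $m$ load constraints is a finite linear program. It is feasible, because singletons have no load, and a basic optimal solution is supported on at most $m+1$ points. By duality it suffices to prove the following. For any edge lengths $d_e\ge0$, with shortest-path pseudometric $d$, some partition satisfies
\begin{equation}\label{eq:dual}
\sum_{Q\in\cQ}\Big(|Q|\psi(|Q|)+\frac1{|Q|}\sum_{v,w\in Q}d(v,w)\Big)\le3840\kappa\sum_ed_e+480D.
\end{equation}
Let $B(v,r)$ denote the closed ball, and define
\[
r(v)=\min\{r\ge0:\psi(|B(v,r)|)\le r\}.
\]
Since $B(w,r+d(v,w))\supseteq B(v,r)$, the function $r(\cdot)$ is $1$-Lipschitz.

\emph{Step 1: the left side of \eqref{eq:dual} can be made at most $10\sum_vr(v)$.}
Scan the nodes in nondecreasing order of $r$. Declare $z$ a center if $d(z,z')>4r(z)$ for all earlier centers $z'$. The balls $B(z,r(z))$ around centers are disjoint, and each node $v$ has a center $z'$ with $r(z')\le r(v)$ and $d(v,z')\le4r(v)$.

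Assign $v$ to this $z'$, unless $v\in B(z,r(z))$ for another center $z$, in which case assign it to $z$. In the latter case $4r(z)<d(z,z')\le r(z)+4r(v)$, so $r(z)\le\frac43r(v)$. Thus the center $z$ of every node $v$ satisfies $d(v,z)\le4r(v)$ and $r(z)\le\frac43r(v)$. The cell $Q$ of $z$ contains $B(z,r(z))$, so $\psi(|Q|)\le r(z)$. By the triangle inequality, the left side of \eqref{eq:dual} is at most $(\frac43+8)\sum_vr(v)$.

\emph{Step 2: $\sum_vr(v)\le384\kappa\sum_ed_e+48D$.}
For $v$ with $r(v)>0$, put $b_i=|B(v,4^{-i}r(v)/2)|$ for $i\ge0$. Let $i=i(v)$ be the first index with $b_{i+1}\ge b_i/16$, and set $s_v=4^{-i-1}r(v)$. Then
\begin{equation}\label{eq:doubling}
|B(v,2s_v)|\le16|B(v,s_v/2)|,\qquad b_0\ge16^i|B(v,2s_v)|,\qquad r(v)<2\psi(b_0).
\end{equation}
The last inequality is the minimality of $r(v)$.

Scan these nodes in nonincreasing order of $s_v$, and keep $v$ if $d(v,v')>s_v+s_{v'}$ for all $v'$ kept earlier. The balls $B(v,s_v)$ around kept nodes are disjoint. For each kept $v$, let $S_v$ be a ball $B(v,a)$ whose boundary is smallest among $a\in[s_v/2,s_v]$. Every $w$ with $r(w)>0$ lies in $B(v,2s_v)$ for some kept $v$, and then $r(w)\le r(v)+2s_v\le\frac32r(v)$. By \eqref{eq:doubling},
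\begin{equation}\label{eq:vitali}
\sum_wr(w)\le24\sum_{v\text{ kept}}r(v)|S_v|.
\end{equation}
The functions $\phi_v=(s_v-d(v,\cdot))_+$ are $1$-Lipschitz and have disjoint supports, so at most two of them vary across any edge. Therefore
\[
\sum_{v\text{ kept}}s_v|\partial S_v|\le2\sum_{v\text{ kept}}\int_0^{s_v}|\partial B(v,a)|\,da=2\sum_{v\text{ kept}}\TV(\phi_v)\le4\sum_ed_e.
\]
If $\kappa|\partial S_v|\ge4^i|S_v|$, then $r(v)|S_v|\le4\kappa s_v|\partial S_v|$. Such terms contribute at most $16\kappa\sum_ed_e$ to the sum on the right of \eqref{eq:vitali}. Otherwise \eqref{eq:doubling} gives
\[
b_0\ge16^i|S_v|\ge\max\{|S_v|,\ \kappa^2|\partial S_v|^2/|S_v|\}.
\]
Since $r(v)<2\psi(b_0)$ and the sets $S_v$ are disjoint, these terms contribute at most $2D$.
\end{proof}

\begin{example}
Take $\psi(s)=1\{s<L\}$ with $L\le n$. On any connected graph, $\kappa=L$ gives $D=0$. So all cells can have size at least $L$ at load $O(L)$, as one also gets by cutting a DFS chain into segments. If $|\partial S|\ge\sqrt{|S|}$ whenever $|S|<L$, then $\kappa=\sqrt L$ already gives $D=0$. This is the load obtained by tiling a 2d grid with squares, but the lemma needs no geometry.
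\end{example}

\subsection{Combining scales}

We will apply Lemma \ref{lem:part} at about $\log n$ scales. The next lemma avoids paying for their number.

\begin{lemma}\label{lem:uncross}
For each $i\in\Z$, let $\cF_i$ be a family of disjoint sets with $4^i\le|S|<4^{i+1}$ and $|\partial S|\le\sqrt{|S|}/\rho$. Then $\sum_i|\cF_i|\le8J(\rho/12)$.
\end{lemma}

\begin{proof}
Keep only the residue class of $i$ modulo $4$ that contains the most sets, say $N\ge\frac14\sum_i|\cF_i|$ of them. Let $S^*$ be what remains of $S$ after removing all kept sets of smaller index. The sets $S^*$ are disjoint.

A node lies in at most one set of each index. So for each kept $T$, the sum of $|S\cap T|/|S|$ over kept $S$ of larger index is at most $\sum_{l\ge1}4\cdot256^{-l}=4/255$. It follows that $\sum_S|S\setminus S^*|/|S|\le4N/255$, and at most $8N/255$ sets have $|S^*|<|S|/2$.

An edge of $\partial S^*$ lies either in $\partial S$, or in $\partial T$ for some $T$ of smaller index. In the second case its end outside $T$ lies in $S^*$, so $T$ and the edge determine $S$. Consequently
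\[
\sum_S\frac{|\partial S^*|}{\sqrt{|S|}}\le2\sum_S\frac{|\partial S|}{\sqrt{|S|}}\le\frac{2N}\rho,
\]
and at most $N/4$ sets have $|\partial S^*|>8\sqrt{|S|}/\rho$. At least $N/2$ sets avoid both exceptions. Each of them has $S^*\ne\emptyset$ and $|\partial S^*|\le12\sqrt{|S^*|}/\rho$.
\end{proof}

Fix an integer $1\le k<n$. Define a set of $O(\log n)$ amplitudes and a nonincreasing cost function by
\[
U=\big\{u\in2^{\Z}:\tfrac1{16}\sqrt{k/n}\le u\le\sqrt k\big\},\qquad \psi_k(a)=a^{-1/2}e^{-a}\,1\{a<k\}.
\]
Roughly, $\psi_k(u^2s)$ is the cost of detecting amplitude $u$ from an average of $s$ unit-variance observations. The cutoff is there because a vector of squared norm $k$ cannot make such an average exceed $u$ once $u^2s\ge k$.

\begin{lemma}\label{lem:scales}
If $\lambda\ge400\sqrt k\mu_k$, there are random routed partitions $\cQ_u$, $u\in U$, each taking at most $m+1$ values, such that $\cQ_u$ has expected loads at most $3840\lambda/u$ and
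\[
\sum_{u\in U}u^2\,\E\sum_{Q\in\cQ_u}|Q|\,\psi_k(u^2|Q|/256)\le C_1k,
\]
where $C_1$ is universal.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:part} with $\kappa=\lambda/u$ and $\psi(s)=\psi_k(u^2s/256)$, and let $\cF_u$ attain the corresponding maximum $D_u$. For $S\in\cF_u$ write $a=u^2|S|$ and $b=\lambda^2|\partial S|^2/|S|$. The contribution of $S$ to $u^2D_u$ is
\[
a\,\psi_k(\max\{a,b\}/256)\le16\sqrt a\,e^{-(a+b)/512}\,1\{b<256k\}.
\]
Fix $l\in\Z$ and $1\le i\le k$. By Lemma \ref{lem:uncross}, the number of pairs $(u,S)$ with $4^l\le a<4^{l+1}$ and $256(i-1)\le b<256i$ is at most $8j$, where $j=J(\lambda/(192\sqrt i))$. If $j>k$, then
\[
\rho_j^2\ge4k\mu_k^2/i\ge4\rho_j^2\min\{k,\log(ej/k)\}/i.
\]
As $i/4<k$, this forces $\log(ej/k)\le i/4$. So $j\le ke^{i/4}$ in every case, and
\[
\sum_uu^2D_u\le\sum_{l\in\Z}\sum_{i\ge1}16\cdot2^{l+1}e^{-4^l/512}e^{-(i-1)/2}\cdot8ke^{i/4}\le Ck.\qedhere
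\]
\end{proof}

\subsection{The estimator}

Let $s$ range over the \emph{labels} $1,2,4,\ldots$ not exceeding $n$, and put $C_0=3(C_1+2)$. A \emph{routing plan} for $k$ consists of a number $0<\Lambda\le2^{25}\sqrt k\mu_k$ and a nonnegative array $p^u_{vws}$, with $u\in U$ and $v,w\in V$, such that:
\begin{itemize}
\item[(P1)] $p^u_{vws}\le1/s$, \ $\sum_{w,s}p^u_{vws}=1$, \ and $\sum_{v,s}p^u_{vws}\le1$.
\item[(P2)] There are numbers $\Delta_u\ge0$ with $\sum_uu^2\Delta_u\le2^{-19}k$ such that, for all $h\in\R^V$,
\[
\sum_{v,w,s}p^u_{vws}|h_v-h_w|\le(\Lambda/u)\TV(h)+\Delta_u\|h\|_\infty.
\]
\item[(P3)] $\sum_uu^2\sum_{v,w,s}p^u_{vws}\,\psi_k(u^2s/4)\le C_0k$.
\end{itemize}
Plans exist. Apply Lemma \ref{lem:scales} with $\lambda=400\sqrt k\mu_k$. For $v,w$ in a cell $Q$ of $\cQ_u$, put mass $1/|Q|$ on $(v,w,s)$, where $s$ is the largest label not exceeding $|Q|$, and take expectations. Properties (P1) and (P3) are immediate. The triangle inequality along the paths gives (P2) with $\Lambda=3840\lambda$ and $\Delta_u=0$. Nonzero $\Delta_u$ will be needed only for the fast algorithm.

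Given a plan, we form an averaging matrix $P_u$ for each $u$. For a node $v$, let $s_*$ be the largest label such that the labels $s\ge s_*$ carry at least half of the mass of $p^u_{v\cdot\cdot}$. Row $v$ of $P_u$ is $(\sum_{s\ge s_*}p^u_{vws})_w$, rescaled to sum to one. Write $\tau_{uv}$ for its Euclidean norm. The rescaling factor is at most $2$. Hence the column sums of $P_u$ are at most $2$, and
\begin{equation}\label{eq:poincare}
\|h-P_uh\|_1\le2(\Lambda/u)\TV(h)+2\Delta_u\|h\|_\infty.
\end{equation}
The entries of row $v$ are at most $4/s_*$, so $\tau_{uv}^2\le4/s_*$. Since the labels $s\le s_*$ carry more than half of the mass, (P3) gives
\begin{equation}\label{eq:cost}
\sum_{u,v}u^2\psi_k(u^2/\tau_{uv}^2)\le2C_0k.
\end{equation}
Let $\cA=\{(u,v):u^2<k\tau_{uv}^2\}$, and define the seminorm and penalty weight
\[
N_k(g)=\frac{256}{\sqrt k}\max\Big\{\sum_{(u,v)\in\cA}b_{uv}\,u\,(P_ug)_v\ :\ |b_{uv}|\le1,\ \sum_{(u,v)\in\cA}u^2|b_{uv}|\le k\Big\},\qquad \nu_k=\frac{5120\Lambda}{\sqrt k}.
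\]
For $k\ge n$, simply set $N_k=\|\cdot\|_2$ and $\nu_k=0$. In all cases $\nu_k\le C\mu_k$. We replace the squared loss in \eqref{eq:fl} by $N_k$:
\begin{equation}\label{eq:est}
\htheta_k\in\argmin_{\theta\in\R^V}F_k(\theta),\qquad F_k(\theta)=N_k(y-\theta)+\nu_k\TV(\theta).
\end{equation}
To avoid choosing $k$, we combine these estimators in the spirit of \citet{lepski}. Let $k$ run through $1,2,4,\dots,\bar k$, where $\bar k$ is the first power of two that is at least $n$. Set $\ttheta_1=\htheta_1$. For $k\ge2$, let $\ttheta_k$ be the projection of $\ttheta_{k/2}$ onto the Euclidean ball with center $\htheta_k$ and radius $C_2\sigma\sqrt k$, where $C_2$ is a large constant depending only on $M$. The \emph{routed fused lasso} is $\htheta_{\rm R}=\ttheta_{\bar k}$.

\section{Analysis for signals of bounded variation}\label{sec:bv}

\subsection{The routed fused lasso}

The seminorm $N_k$ controls the Euclidean norm of vectors with small total variation, yet it measures noise as if the dimension were $k$.

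\begin{lemma}\label{lem:norm}
For every routing plan and every $g\in\R^V$:
\[
\text{\rm(a)}\ \ \|g\|_2\le N_k(g)+\nu_k\TV(g);\qquad
\text{\rm(b)}\ \ N_k(g)\le2^{10}\|g\|_2;\qquad
\text{\rm(c)}\ \ \E N_k(\xi)\le C\sqrt k.
\]
\end{lemma}

\begin{proof}
The case $k\ge n$ is trivial, so let $k<n$.

(a) By homogeneity assume $\|g\|_2^2=k$. Let $A_u=\{v:|g_v|>4u\}$. Summing a geometric series gives $\sum_uu^2|A_u|\le k/12$. The coordinates with $|g_v|>\frac12\sqrt{k/n}$ carry at least $3k/4$ of the squared norm. For each of them, $U$ contains some $u\in[|g_v|/8,|g_v|/4)$. Therefore
\begin{equation}\label{eq:layers}
3k/256\le\sum_uu^2|A_u|\le k.
\end{equation}
Write $[g]_a$ for $g$ clipped coordinatewise to $[-a,a]$, and decompose
\[
g=[g]_u+h^u+f^u,\qquad h^u=[g]_{2^{10}u}-[g]_u,\qquad f^u=g-[g]_{2^{10}u}.
\]
For $v\in A_u$ we have $|h^u_v|\ge3u$, and so
\[
|(P_ug)_v|\ge2u-|(h^u-P_uh^u)_v|-|(P_uf^u)_v|.
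\]
If $(u,v)\notin\cA$, then $|(P_ug)_v|\le\tau_{uv}\sqrt k\le u$. Take $b_{uv}=\mathrm{sign}((P_ug)_v)1\{v\in A_u\}$ on $\cA$, which is feasible by \eqref{eq:layers}. Then
\[
\frac{\sqrt k}{256}N_k(g)\ge\sum_uu\big(u|A_u|-\|h^u-P_uh^u\|_1-2\|f^u\|_1\big).
\]
Each positive number lies in at most ten of the intervals $(u,2^{10}u)$, so $\sum_u\TV(h^u)\le10\TV(g)$. With \eqref{eq:poincare} and $\|h^u\|_\infty\le2^{10}u$, this gives
\[
\sum_uu\|h^u-P_uh^u\|_1\le20\Lambda\TV(g)+k/256.
\]
Also,
\[
2\sum_uu\|f^u\|_1\le2\sum_v|g_v|\sum_{u<2^{-10}|g_v|}u\le k/256.
\]
Combining these bounds with \eqref{eq:layers} yields $N_k(g)\ge\sqrt k-\nu_k\TV(g)$.

(b) For feasible $b$, extended by zero outside $\cA$, let $x_u=P_u^\top b_{u\cdot}$. Then $\|x_u\|_1\le\|b_{u\cdot}\|_1$ and $\|x_u\|_\infty\le2$. Hence
\[
\Big\|\sum_uux_u\Big\|_2^2\le2\sum_u\sum_{u'\le u}uu'\|x_u\|_1\|x_{u'}\|_\infty\le8\sum_uu^2\|b_{u\cdot}\|_1\le8k,
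\]
and the claim follows from Cauchy--Schwarz.

(c) We have $b_{uv}u(P_u\xi)_v\le2u^2|b_{uv}|+u(|(P_u\xi)_v|-2u)_+$. For $(u,v)\in\cA$,
\[
\E(|(P_u\xi)_v|-2u)_+\le\tau_{uv}e^{-2u^2/\tau_{uv}^2}\le u\,\psi_k(u^2/\tau_{uv}^2).
\]
Now sum and use \eqref{eq:cost}.
\end{proof}

Part (a) shows that $F_k$ is coercive, so minimizers exist. With the triangle inequality it also gives
\begin{equation}\label{eq:sharp}
\|\theta-\theta_0\|_2\le F_k(\theta)+F_k(\theta_0)\qquad\text{for all }\theta.
\end{equation}
Thus any minimizer in \eqref{eq:est} satisfies, with room to spare,
\begin{equation}\label{eq:det}
\|\htheta_k-\theta_0\|_2\le4F_k(\theta_0)+\sigma=4N_k(\epsilon)+4\nu_k\TV(\theta_0)+\sigma.
\end{equation}

\begin{theorem}\label{thm:upper}
Let $G$ be any connected graph, and assume \eqref{eq:model} and \eqref{eq:subg}. For every $t\ge0$,
\[
\sup_{\theta_0\in\BV_G(t)}\E\|\htheta_{\rm R}-\theta_0\|_n^2\le C\,R_G(t,\sigma),
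\]
where $C$ depends only on $M$. The same holds if the $\htheta_k$ are replaced by any estimators satisfying \eqref{eq:det}.
\end{theorem}

\begin{proof}
Let $\epsilon'$ be an independent copy of $\epsilon$. The coordinates of $\epsilon-\epsilon'$ are symmetric, and their tail probabilities are at most $C$ times those of $4\sigma\xi_v$. Jensen's inequality and the comparison principle for symmetric sums \citep[Lemma 4.6]{lt} give
\[
\E\Phi(N_k(\epsilon))\le\E\Phi(C\sigma N_k(\xi))
\]
for every nonnegative, nondecreasing convex $\Phi$. By Lemma \ref{lem:norm}(b,c) and Gaussian concentration, there is then a constant $C_3$ such that $\zeta_k=(N_k(\epsilon)-C_3\sigma\sqrt k)_+$ satisfies $\E\zeta_k^2\le C\sigma^2e^{-k}$.

Let $k_*\le\bar k$ be the smallest power of two with $t\mu_{k_*}\le\sigma\sqrt{k_*}$. Every integer $k\ge1$ has either $k\ge k_*/2$ or $t^2\mu_k^2>\sigma^2k_*/2$. Hence $\sigma^2k_*\le2nR_G(t,\sigma)$.

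For powers of two $k\ge k_*$ we have $\nu_kt\le C\sigma\sqrt k$. If $C_2$ is large enough, \eqref{eq:det} shows that $\theta_0$ is within $4\zeta_k$ of the $k$th ball. As $\ttheta_{k_*}$ lies in its ball,
\[
\|\ttheta_{k_*}-\theta_0\|_2\le2C_2\sigma\sqrt{k_*}+4\zeta_{k_*}.
\]
Projections are nonexpansive, so each later step increases the distance to $\theta_0$ by at most $4\zeta_k$. Minkowski's inequality now gives $(\E\|\htheta_{\rm R}-\theta_0\|_2^2)^{1/2}\le C\sigma\sqrt{k_*}$.
\end{proof}

\subsection{Minimax lower bound over general graphs}

The sets defining $\rho_j$ embed a $j$-dimensional $\ell_1$ ball of radius $t\rho_j$ in $\BV_G(t)$. The classical lower bound for $\ell_1$ balls \citep{dj} then matches Theorem \ref{thm:upper}. Appendix \ref{app:lower} gives a self-contained proof.

\begin{theorem}\label{thm:lower}
Let $G$ be any connected graph, and let the errors be i.i.d.\ $N(0,\sigma^2)$. For every $t\ge0$,
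\[
\inf_{\htheta}\sup_{\theta_0\in\BV_G(t)}\E\|\htheta-\theta_0\|_n^2\ge c\,R_G(t,\sigma).
\]
\end{theorem}

\subsection{Trees and grids}

The following consequences are proved in Appendices \ref{app:cor} and \ref{app:fl}.

\begin{corollary}\label{cor:tree}
Let $G$ be a tree, and let $L_j$ be the largest $L$ such that $G$ can be cut into $j$ subtrees with at least $L$ nodes each. Replacing $\rho_j^2$ by $L_j$ in \eqref{eq:rate} changes $R_G$ by at most a factor of $4$. If $G$ has maximum degree $d$, then
\[
R_G(t,\sigma)\ge c\min\{\sigma^2,\ \sigma^{4/3}t^{2/3}d^{-1/3}n^{-2/3}\}.
\]
\end{corollary}

\begin{corollary}\label{cor:grid}
Suppose $G$ has maximum degree $d$, and $|\partial S|\ge c_0\sqrt{|S|}$ whenever $|S|\le n/2$. Then for $t>0$, up to constants depending on $d$ and $c_0$,
\[
nR_G(t,\sigma)\asymp\sigma^2+\min\Big\{t^2,\ \sigma t\sqrt{\log(e+\sigma n/t)},\ \sigma^2n\Big\}.
\]
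\end{corollary}

Corollary \ref{cor:grid} covers bounded-degree expanders and, by \citet{bl}, cubical grids of any fixed dimension at least two. It shows that the lower bound of \citet{swt} has the right logarithm on the 2d grid. For that particular graph, Haar thresholding and the weak $\ell_1$ estimate of \citet{cdpx} offer another route to the upper bound. The fused lasso, however, does not attain it.

\begin{proposition}\label{prop:fl}
Let $G$ be the $\sqrt n\times\sqrt n$ grid, let $t=\sqrt n$, and let the errors be i.i.d.\ $N(0,1)$. For large $n$ and every deterministic $\lambda\ge0$, the estimator \eqref{eq:fl} satisfies
\[
\sup_{\theta_0\in\BV_G(t)}\E\|\htheta_G-\theta_0\|_n^2\ge c\,(\log n)^{1/4}R_G(t,1).
\]
\end{proposition}

\section{Computation in almost-linear time}\label{sec:comp}

The plan built in Section \ref{sec:method} may have $n^2$ entries per amplitude, and it refers to $\mu_k$, which we are not given. Neither is an obstacle.

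\begin{theorem}\label{thm:fast}
There is a randomized algorithm that takes $G,y,\sigma,M$ as input and, with probability at least $1-1/n$ over internal randomness independent of $y$, implements an estimator satisfying the bound of Theorem \ref{thm:upper}. It uses $m^{1+o(1)}$ arithmetic operations when $\|y\|_\infty/\sigma$ is polynomially bounded in $n$. In general the cost is multiplied by a polylogarithmic function of this ratio.
\end{theorem}

The proof is in Appendix \ref{app:fast}. We cut the DFS ordering of a cut-approximating tree into blocks, each smaller by a polylogarithmic factor than the cells we need. A node then has to reach only polylogarithmically many blocks. Random colorings of the blocks turn this into a flow problem with polylogarithmically many commodities. Once a plan is found, $O(\log n)$ ordinary fused lasso computations suffice to achieve \eqref{eq:det}.

\section{Discussion}\label{sec:disc}

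Table \ref{tab} summarizes the rates. Theorems \ref{thm:upper} and \ref{thm:lower} extend to positive edge weights with the same proofs: $|\partial S|$ becomes the weight of the cut, and loads are measured per unit weight.

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|c|c|}
\hline
Graph & Bounds of \citet{dfs} & Minimax MSE\\
\hline
Any connected graph & at most $t^{2/3}n^{-2/3}$ & $R_G(t,1)$\\
Tree of maximum degree $d$ & also at least $t^{2/3}d^{-4/3}n^{-2/3}$ & $R_G(t,1)$, with $L_j$ for $\rho_j^2$\\
2d grid, $t=\sqrt n$ & at most $n^{-1/3}$ & $n^{-1/2}\log^{1/2}n$\\
\hline
\end{tabular}
\caption{\small\it Rates for $\sigma=1$, up to constants. Every rate in the last column is attained in $m^{1+o(1)}$ time.}
\label{tab}
\end{table}

The computational result is theoretical. Our constants are large, the flow algorithms we invoke are not yet practical, and we have run no experiments. We do not know whether the minimax rate can be attained on every graph in exactly linear time, and we have assumed that $\sigma$ is known. It also remains to determine the largest possible ratio between the risk of the fused lasso and $R_G$, which by Proposition \ref{prop:fl} is at least of order $\log^{1/4}n$.

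\appendix
\section{Proofs}\label{app}

\subsection{Proof of Theorem \ref{thm:lower}}\label{app:lower}

Consider first a Gaussian mean drawn uniformly from the $2l$ points $\pm ae_1,\dots,\pm ae_l$ of $\R^l$, where $a^2\le\frac12\sigma^2\log(2l)$. Let $\P_0=N(0,\sigma^2I)$. By Cauchy--Schwarz, each of the $2l$ hypotheses gives an event $A$ probability at most $(e^{a^2/\sigma^2}\P_0(A))^{1/2}$. Summing over the decision regions of a test, its average success probability is at most $(e^{a^2/\sigma^2}/2l)^{1/2}\le2^{-1/4}$. The points have squared distances at least $2a^2$, so the Bayes risk is at least $(1-2^{-1/4})a^2/2\ge a^2/20$.

Let $R^*$ be the minimax risk for the loss $\|\cdot\|_2^2$. Taking $l=1$ along the direction of the constant vectors shows that $R^*\ge c\sigma^2$.

Next fix $k<j\le n$ and sets $S_1,\dots,S_j$ attaining $\rho_j$. The vectors $1_{S_i}/\sqrt{|S_i|}$ are orthonormal, and each has total variation at most $1/\rho_j$. Put
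\[
q=\Big\lceil\frac k{\log(ej/k)}\Big\rceil\le k,\qquad l=\lfloor j/q\rfloor,\qquad a=\min\Big\{\frac{t\rho_j}q,\ \sigma\sqrt{\tfrac12\log(2l)}\Big\}.
\]
Form $q$ disjoint groups of $l$ of these vectors, and use the prior above independently in each group. The resulting signal lies in $\BV_G(t)$, and Bayes risks add over groups, so $R^*\ge qa^2/20$. We have
\[
q\log(2l)\ge\tfrac13q\log(ej/q)\ge k/3,\qquad 1/q\ge\tfrac12\min\{1,\log(ej/k)/k\}.
\]
Maximizing over $j$ gives $R^*\ge\frac1{120}\min\{t^2\mu_k^2,\sigma^2k\}$.

Finally let $k_0$ be the smallest integer with $t^2\mu_{k_0}^2\le\sigma^2k_0$, so that $nR_G\le2\sigma^2k_0$. If $k_0=1$, use $R^*\ge c\sigma^2$. Otherwise use the last bound with $k=k_0-1$.\qed

\subsection{Proofs of Corollaries \ref{cor:tree} and \ref{cor:grid}}\label{app:cor}

Let $G$ be a tree, and let $\tilde\mu_k$ be defined as in \eqref{eq:rate} with $L_j$ in place of $\rho_j^2$. Boundary size is additive over connected components, and the square root is subadditive. So each of the $j$ sets attaining $\rho_j$ has a component with ratio at least $\rho_j$, and hence with at least $\rho_j^2$ nodes. Growing these components into a partition shows that $L_j\ge\rho_j^2$, so $\tilde\mu_k\ge\mu_k$.

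Conversely, in a partition into $j$ subtrees, more than $j/2$ parts have at most two boundary edges. Hence $L_j\le4\rho_{\lfloor j/2\rfloor+1}^2$, which gives $\tilde\mu_{2k}^2\le4\mu_k^2$. This proves the first claim.

For the second, root the tree. A minimal rooted subtree with at least $L$ nodes has at most $dL$ nodes. Removing such subtrees repeatedly gives $L_j\ge\max\{1,\lfloor n/(dj)\rfloor\}\ge n/(2dj)$. Taking $j=k+1$, we get $\tilde\mu_k^2\ge n/(4dk^2)$ for $k<n$. Minimizing over $k$ proves the bound.

For Corollary \ref{cor:grid}, singletons give $\rho_j\ge1/d$. One of any two disjoint sets has at most $n/2$ nodes, so $\rho_j\le1/c_0$. Therefore $\mu_k^2\asymp\min\{1,\log(en/k)/k\}$ for $k<n$. The three terms in the formula correspond to the choices $k=1$, $k\asymp(t/\sigma)\sqrt{\log(e+\sigma n/t)}$ and $k=n$ in \eqref{eq:rate}.\qed

\subsection{Proof of Proposition \ref{prop:fl}}\label{app:fl}

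By Corollary \ref{cor:grid}, it suffices to bound the worst-case value of $\E\|\htheta_G-\theta_0\|_2^2$ below by $ct\log^{3/4}n$. For an $\ell\times\ell$ box, let $X$ be the maximum of $\sum_{v\in S}\epsilon_v/\mathrm{Per}(S)$ over its nonempty subsets $S$, where $\mathrm{Per}$ is the edge perimeter in $\Z^2$. \citet{dw} prove that $\E X\ge c\log^{3/4}\ell$ for large $\ell$. Since $\mathrm{Per}(S)\ge\sqrt{|S|}$, $X$ is a $1$-Lipschitz function of $\epsilon$. With $\ell=\lfloor n^{1/10}\rfloor$, there is therefore a number $b\ge1$ with $b\asymp\log^{3/4}n$ and $\P(X\ge2b)\ge1/2$.

Suppose $\lambda\le b$, and take $\theta_0=0$. The optimality conditions for \eqref{eq:fl} give $\sum_{v\in S}(y_v-\htheta_{G,v})\le\lambda|\partial S|$ for every $S$. A box with $X\ge2b$ thus contains a set on which $\htheta_G$ sums to at least $b\sqrt{|S|}$, and so contributes at least $1$ to the squared error. There are $cn^{4/5}$ disjoint boxes, which is more than enough.

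Suppose $\lambda>b$. Let $\theta_0$ equal $b$ at $\lfloor t/(4b)\rfloor$ interior nodes with disjoint closed neighborhoods, and zero elsewhere. If the error is less than $b/2$ throughout the neighborhood of such a node $v$, then $v$ is a strict local maximum of $\htheta_G$. Optimality then gives $\htheta_{G,v}=y_v-4\lambda$, which forces $\epsilon_v>0$. So each neighborhood contributes at least $b^2/8$ in expectation, for a total of $ctb$.\qed

\subsection{Proof of Theorem \ref{thm:fast}}\label{app:fast}

We use four known results.
\begin{itemize}
\item[(T1)] In $m\,\mathrm{polylog}\,n$ time one can build a rooted tree with leaf set $V$ that has the following property with high probability. Let $V_f$ be the set of leaves below a tree edge $f$. Every $S\subseteq V$ can be separated from $V\setminus S$ by deleting a set $F_S$ of tree edges with $\sum_{f\in F_S}|\partial V_f|\le\alpha|\partial S|$, where $\alpha=\mathrm{polylog}\,n$ \citep{rst,peng,adk}.
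\item[(T2)] A minimum-cost flow in a network with $m'$ arcs and polynomially bounded integer data can be found in $(m')^{1+o(1)}$ time \citep{chen,brand}.
\item[(T3)] Such a flow decomposes into at most $m'$ paths and cycles. The endpoints and values of the paths can be listed in $O(m'\log m')$ time with dynamic trees \citep{st}.
\item[(T4)] Problem \eqref{eq:fl} can be solved to accuracy $\delta$ in each coordinate with $O(\log(2+\|y\|_\infty/\delta))$ maximum flow computations on networks of size $O(m)$ \citep{hoch,cd}.
\end{itemize}
Assume that the tree in (T1) has its stated property, and fix $k<n$. Steps 1--3 describe a procedure that takes a number $\lambda$ and either rejects it or returns an array satisfying (P1)--(P3) with $\Lambda=23041\lambda$. With high probability it does not reject when $\lambda\ge400\sqrt k\mu_k$. We try all powers of two in $[1/n,800\sqrt n]$ and keep the smallest that is not rejected. By \eqref{eq:range} it is at most $800\sqrt k\mu_k$, so the result is a routing plan.

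\paragraph{Step 1: blocks.}
List $V$ in the DFS order of the tree, so that every $V_f$ is an interval. Put $\beta=4\alpha^2+2^{25}|U|$. For $u\in U$, put $L=\max\{1,\lfloor1/(\beta u^2)\rfloor\}\le n$, and cut the list into consecutive \emph{blocks} with sizes in $[L,2L)$.

Call $f$ \emph{weak} if $|\partial V_f|<\sqrt{\min\{|V_f|,L\}}/\lambda$. Call a block \emph{bad} if it meets both $V_f$ and its complement for some weak $f$. Reject $\lambda$ if, for some $u$, more than $15k$ blocks are bad. Otherwise we claim that, summing over blocks $I$,
\begin{equation}\label{eq:blocks}
\sum_I\frac1{|I|}\sum_{v,w\in I}|h_v-h_w|\le\frac\lambda u\TV(h)+\frac{60k}{\beta u^2}\|h\|_\infty\qquad\text{for all }h.
\end{equation}
This is trivial if $L=1$, so assume $2\le L\le1/(\beta u^2)$. Each bad block contributes at most $4L\|h\|_\infty$, which accounts for the last term. For the other blocks it suffices, by integrating over level sets, to consider $h=1_S$. Any pair with $h_v\ne h_w$ is separated by some $f\in F_S$. An interval $V_f$ splits at most two blocks, so an edge $f$ that is not weak contributes at most
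\[
\sum_I\frac{2|I\cap V_f|\,|I\setminus V_f|}{|I|}\le2\min\{|V_f|,L\}\le2\lambda\sqrt L\,|\partial V_f|.
\]
Weak edges split only bad blocks. The total is at most $2\lambda\sqrt L\alpha|\partial S|\le(\lambda/u)|\partial S|$, proving \eqref{eq:blocks}.

Now suppose $\lambda\ge400\sqrt k\mu_k$, so that $J(\lambda/4)\le k$ by \eqref{eq:range}. A weak interval of size at most $L$ that splits a block lies within that block and its two neighbors. Such intervals are disjoint when their blocks are at least three apart, so they account for at most $3k$ bad blocks.

Scan the larger weak intervals in nondecreasing order of size. Select one if at least $L$ of its nodes lie outside the intervals already selected. These remainders are disjoint. The intervals are nested or disjoint, so the boundary of a selected interval is charged only to its own remainder and to that of its selected parent. Hence at least half of the remainders have boundary at most $4\sqrt L/\lambda$, and at most $2k$ intervals are selected.

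An unselected large weak interval has fewer than $L$ nodes outside its selected subintervals. Each of its ends is therefore less than $L$ positions from one of the at most $4k$ ends of selected intervals. This accounts for at most $12k$ bad blocks. So $\lambda$ is not rejected at this step.

\paragraph{Step 2: a flow network.}
Let $H=\lceil C\log n\rceil$ and $q=\lceil512\beta\log n\rceil$. For each $u$, draw $H$ independent colorings, each giving the blocks independent uniform colors from $\{1,\dots,q\}$. A \emph{class} is the union of the blocks with a given color in a given coloring. There are $Hq$ classes, and each block belongs to $H$ of them. The network for $u$ has:
\begin{itemize}
\item a source with supply $1$ and a sink with demand $1$ for every node;
\item a copy of $G$ for every class $\cC$, with capacity $\kappa_u=3840\lambda/u$ in each direction on each edge;
\item for every $v,\cC$ and label $s$, an arc from source $v$ to node $v$ of copy $\cC$, with capacity $L/(Hs)$ and unit cost $u^2\psi_k(u^2s/4)$;
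\item for every $\cC$ and $w\in\cC$, an uncapacitated arc from node $w$ of copy $\cC$ to sink $w$.
\end{itemize}
We take the disjoint union of these networks over $u$. It has $m\,\mathrm{polylog}\,n$ arcs. Let $\ell_{ue}$ be the total flow on all copies of $e$ at amplitude $u$, divided by $\kappa_u$. Every feasible flow has $\ell_{ue}\le W:=2Hq$.

A feasible flow with cost at most $C_0k$ and all $\ell_{ue}\le6$ yields the required array. Decompose it into paths. For a path that leaves source $v$ with label $s$ and ends at sink $w'$, spread its value evenly over the entries $p^u_{vws}$ with $w$ in the block of $w'$. Then
\[
p^u_{vws}\le H\cdot\frac L{Hs}\cdot\frac1L=\frac1s,
\]
and the rest of (P1) follows from the supplies and demands. Property (P3) is the bound on the cost. Property (P2) follows from $|h_v-h_w|\le|h_v-h_{w'}|+|h_{w'}-h_w|$ and \eqref{eq:blocks}, with $\Lambda=(6\cdot3840+1)\lambda$ and $u^2\Delta_u=60k/\beta$.

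We next show that if $\lambda\ge400\sqrt k\mu_k$, then with high probability
\begin{equation}\label{eq:witness}
\text{some feasible flow has cost at most }(C_1+2)k\text{ and all }\ell_{ue}\le1.
\end{equation}
Take the partitions from Lemma \ref{lem:scales}, which are used only in this analysis. For a cell $Q$, put $\gamma=2L/|Q|+1/q$, and call a class $\cC$ \emph{light} if $|Q\cap\cC|\le4\gamma|Q|$. In one coloring, the class of a given $w\in Q$ contains at most $\gamma|Q|$ nodes of $Q$ in expectation, so it is light with probability at least $3/4$. By Hoeffding's inequality, $w$ lies in at least $H/2$ light classes except with probability $e^{-H/8}$. There are at most $(m+1)n|U|$ triples $(u,Q,w)$, so with high probability this holds for all of them.

Send $1/|Q|$ from each $v\in Q$ to each $w\in Q$ along the prescribed path, divided equally among the light classes containing $w$. Then $v$ sends at most $8\gamma/H$ into any class. It may therefore use any label up to $\min\{|Q|/32,qL/16\}\le L/(8\gamma)$, and we take the largest. If there is no such label, use label $1$ and divide equally among all $H$ classes containing $w$. In both cases the label satisfies $s\ge\min\{|Q|/64,qL/32\}$. Since $u^2L\ge1/(2\beta)$,
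\[
\psi_k(u^2s/4)\le\psi_k(u^2|Q|/256)+\psi_k(2\log n)\le\psi_k(u^2|Q|/256)+n^{-2}.
\]
Averaging these flows over the random partitions, and using $\sum_uu^2\le2k$, proves \eqref{eq:witness}.

\paragraph{Step 3: finding the flow.}
We use multiplicative weights \citep{ahk}, starting from $\omega_{ue}=1$. In each of $T=\lceil W\log(m|U|)\rceil$ rounds, use (T2) to minimize
\[
\frac{\text{cost}}{(C_1+2)k}+\frac{\sum_{u,e}\omega_{ue}\ell_{ue}}{\sum_{u,e}\omega_{ue}}
\]
over feasible flows. Reject $\lambda$ unless the flow found has value at most $3$. Otherwise multiply each $\omega_{ue}$ by $1+\ell_{ue}/W$. Under \eqref{eq:witness} the minimum is at most $2$. This leaves room to round costs to $O(\log n)$ bits, and the capacities have a common denominator of polynomial size.

If no round rejects, the total weight is at most $m|U|e^{3T/W}\le e^{4T/W}$. Since $1+x\ge2^x$ on $[0,1]$, the average of each $\ell_{ue}$ over the rounds is at most $4/\log2<6$. The average cost is at most $3(C_1+2)k=C_0k$. So the average flow is of the kind required in Step 2.

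By (T3), the plan is specified by $m\,\mathrm{polylog}\,n$ entries indexed by node, block and label. We can therefore compute the $\tau_{uv}$, and apply $P_u$ and $P_u^\top$, in $m\,\mathrm{polylog}\,n$ time. The maximum defining $N_k(g)$ is a fractional knapsack problem, solved by sorting the values $|(P_ug)_v|/u$. Its maximizer also gives a subgradient of $N_k$.

\paragraph{Step 4: computing the estimate.}
We use proximal subgradient steps with geometrically decreasing step sizes, in the manner of \citet{goffin}. Put $K=2^{10}$, $K'=4K^2+1$ and $F_0=F_k(\theta_0)$. Start from $\theta=0$ and $\eta=\max\{F_k(0),\sigma\}$. Given $\theta$, take a subgradient $z$ of $f=N_k(y-\cdot)$ at $\theta$, and let
\[
\theta^+=\argmin_\vartheta\ \tfrac12\|\theta-\eta z-\vartheta\|_2^2+\eta\nu_k\TV(\vartheta).
\]
Replace $\theta$ by an approximation to $\theta^+$ with Euclidean error at most $\eta/4$, and replace $\eta$ by $(1-1/(4K'))\eta$. Stop when $K'\eta\le\sigma$. There are $O(\log(n+\|y\|_\infty/\sigma))$ steps. Each is an instance of \eqref{eq:fl}, which we solve by (T4) and (T2) after rounding its inputs to precision $\sigma n^{-O(1)}$.

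We show by induction that $r:=\|\theta-\theta_0\|_2\le4F_0+K'\eta$, which gives \eqref{eq:det} at termination. Initially this follows from \eqref{eq:sharp}. Write $r_+=\|\theta^+-\theta_0\|_2$ and $\delta=\|\theta^+-\theta\|_2$. Strong convexity of the proximal objective, and the fact that $f$ is convex and $K$-Lipschitz, give respectively
\begin{align*}
2\eta\big(z^\top(\theta^+-\theta_0)+\nu_k\TV(\theta^+)-\nu_k\TV(\theta_0)\big)&\le r^2-r_+^2-\delta^2,\\
f(\theta^+)-f(\theta_0)&\le z^\top(\theta^+-\theta_0)+2K\delta.
\end{align*}
Hence $2\eta(F_k(\theta^+)-F_0)\le r^2-r_+^2+4K^2\eta^2$. By \eqref{eq:sharp},
\[
r_+^2+2\eta r_+\le r^2+4\eta F_0+4K^2\eta^2.
\]
Let $b=4F_0+(K'-\frac12)\eta$. The induction hypothesis is $r\le b+\eta/2$, so the right side is at most $b^2+2\eta b$. Thus $r_+\le b$. Adding the error $\eta/4$ gives $4F_0+(K'-\frac14)\eta$, which is the claim for the new step size.

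Finally, we repeat Steps 1--4 for the $O(\log n)$ powers of two $k<n$. The projections defining $\htheta_{\rm R}$ take $O(n\log n)$ time, and Theorem \ref{thm:upper} applies.\qed

\end{document}
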